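\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm,mathtools}
\usepackage[margin=1.3in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\d}{\textup{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[Embedded minimal Lagrangian tori in $S^2\times S^2$]{Embedded minimal Lagrangian tori in $S^2\times S^2$ are products of great circles}
\author{Claude}
\date{Autonomous unpublished manuscript}

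\begin{document}

\begin{abstract}
We prove the Lagrangian analogue of Lawson's conjecture in $S^2\times S^2$: a closed orientable embedded minimal Lagrangian surface is a product of two great circles or is congruent to the antidiagonal sphere. We also show that any two closed minimal Lagrangian surfaces in $S^2\times S^2$ intersect. As a corollary, the area has no critical point in the Hamiltonian isotopy class of any exotic monotone torus.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{minimal Lagrangian surface} in a K\"ahler surface $(M,J,\omega)$ is an immersion $F:\Sigma^2\to M$ which satisfies
\begin{align*}
F^*\omega=0,\qquad \vec H=0,
\end{align*}
where $\vec H$ is the mean curvature vector. When $M$ is K\"ahler--Einstein, these surfaces are the stationary solutions of the Lagrangian mean curvature flow, and they are the natural candidates for canonical representatives of Hamiltonian isotopy classes. The two model spaces with positive Einstein constant are $\CP^2$ and the product $S^2\times S^2$ of two round spheres of the same radius.

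Both spaces contain a large supply of immersed minimal Lagrangian tori. In $S^2\times S^2$, which is the Grassmannian of oriented planes in $\R^4$, the Gauss map of every minimal torus of $S^3$ is an example (see \cite{CU}, \cite{Hitchin}, and \cite{KZ}, \cite{Zeng} for loop group constructions). Embedded examples are expected to be rare, in analogy with Lawson's conjecture on minimal tori in $S^3$, which is now a theorem of Brendle \cite{Brendle}. For $\CP^2$ this expectation was formulated by Oh \cite{Oh94}. Its orientable case was recently confirmed by Luo, Ma and Yin \cite{LMY}, who showed that the Clifford torus is the only embedded minimal Lagrangian torus there.

This paper is concerned with $S^2\times S^2$. Here the totally geodesic Lagrangian surfaces are the products of two great circles and the graphs of orientation-reversing isometries of $S^2$. We call the latter \emph{antidiagonal spheres}, since they are congruent to the graph of the antipodal map. A closed orientable embedded Lagrangian surface is a sphere or a torus, and a minimal Lagrangian sphere is antidiagonal \cite{CU}. Hence the classification of the orientable embedded examples comes down to the following question.

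\begin{Question}\label{Q}
Is every embedded minimal Lagrangian torus in $S^2\times S^2$ a product of two great circles?
\end{Question}

Symplectic topology alone does not decide this, because $S^2\times S^2$ contains infinitely many inequivalent monotone Lagrangian tori \cite{Vianna}. Brendle's theorem does not apply either, since self-intersections of a surface in $S^3$ need not produce self-intersections of its Gauss image. To our knowledge, the answer was known only under additional hypotheses. Castro and Urbano \cite{CU} proved that a minimal Lagrangian torus is a product of great circles if its Gauss curvature does not change sign, if it is Hamiltonian stable, or if it has index two. They also found an embedded minimal Lagrangian Klein bottle.

Our starting point is the work of Lee \cite{Lee} on Lagrangian self-shrinkers in $\C\times\C$ with a hyperplane of symmetry. A reflection of one factor changes $\omega=\omega_1+\omega_2$ into $\pm\tilde\omega$, where $\tilde\omega=\omega_1-\omega_2$. Lee observed that a symmetric surface is therefore Lagrangian for both forms, so that its two components have rank one and it splits into a product of curves. The form $\tilde\omega$ is also available on $S^2\times S^2$. Without a symmetry it need not vanish on the whole surface, but on a Lagrangian torus it vanishes somewhere. We show that, for an embedded minimal torus, the splitting of the tangent plane at such a point persists to second order and then spreads over the surface. This answers Question \ref{Q}.

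\begin{thm}\label{MTHM}
A closed orientable embedded minimal Lagrangian surface in $S^2\times S^2$ is a product of two great circles or an antidiagonal sphere.
\end{thm}

The Klein bottle of \cite{CU} shows that orientability cannot be dropped. We do not classify the non-orientable examples.

The role of the symmetry is taken over by an inequality between pairs of points (Proposition \ref{GI}). Two-point maximum principles for minimal surfaces go back to Frankel \cite{Frankel} and Brendle \cite{Brendle}. From \cite{LMY} we take three ideas: to normalize lifts by a complex determinant, to show that an extremum of their inner product lies over a point of intersection, and to recover the cubic form from an expansion near the diagonal. In $\CP^2$ these are combined with a nonlinear barrier that bounds the Gauss curvature. We proceed differently, by lifting the two factors separately and giving them \emph{arbitrary weights}. The maximum principle holds for all weights, and it can degenerate only at complex points of the reflected structure. Optimizing over the weights gives an estimate which is strongest exactly where the tangent plane splits.

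The same maximum principle yields a Frankel property in codimension two.

\begin{thm}\label{FR}
Any two closed immersed minimal Lagrangian surfaces in $S^2\times S^2$, orientable or not, intersect.
\end{thm}

Here minimality cannot be replaced by monotonicity, as there is a monotone torus disjoint from the antidiagonal \cite{EP}.

We give two applications. The first concerns Oh's problem \cite{Oh93} of minimizing area in a Hamiltonian isotopy class. A Lagrangian is \emph{monotone} if the Maslov index of discs with boundary on it is a fixed positive multiple of their symplectic area. An embedded monotone torus is \emph{exotic} if it is not Hamiltonian isotopic to a product of great circles.

\begin{cor}\label{EX}
An embedded monotone Lagrangian torus in $S^2\times S^2$ which is critical for the area under Hamiltonian deformations is a product of two great circles. In particular, none of the infinitely many Hamiltonian isotopy classes of exotic tori contains an area minimizer.
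\end{cor}

The second application is to minimal surfaces of any genus in $S^3$.

\begin{cor}\label{CH}
Let $X:\Sigma^2\to S^3$ be a closed oriented immersed minimal surface with unit normal $N$. If $X(\Sigma)$ is neither a great sphere nor a Clifford torus, then there are $p,q\in\Sigma$ and $0<\theta<\pi$ such that
\begin{align*}
X(q)=\cos\theta\,X(p)+\sin\theta\,N(p),\qquad N(q)=-\sin\theta\,X(p)+\cos\theta\,N(p).
\end{align*}
\end{cor}

In Section 2 we introduce the reflected structure and recall two results of Castro and Urbano. Section 3 contains the local equations for lifts to $S^3\times S^3$. The maximum principle and the two-point inequality are established in Section 4, and the results stated above are deduced in Section 5.

\section{Preliminaries}

All surfaces are smooth and connected. Let $\ip{\ }{\ }$ be the hermitian product of $\C^2$, linear in the first variable. For $\psi=(z,w)\in\C^2$ we put $\psi^*=(-\bar w,\bar z)$. Then
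\begin{align}\label{star}
(\lambda\psi)^*=\bar\lambda\psi^*,\quad \psi^{**}=-\psi,\quad \ip{\psi^*}{\chi^*}=\overline{\ip{\psi}{\chi}},
\end{align}
and $SU(2)$ consists of the matrices with columns $\psi,\psi^*$, where $|\psi|=1$.

Our statements are invariant under scaling. We therefore take $S^2=\CP^1$ with curvature $4$, so that the Hopf map $\pi:S^3\to S^2$ is a Riemannian submersion. Its horizontal space at $\psi$ is $\C\psi^*$. If $d=\dist(\pi(\psi),\pi(\chi))$, then
\begin{align}\label{dist}
|\ip{\chi}{\psi}|=\cos d,\qquad |\ip{\chi}{\psi^*}|=\sin d.
\end{align}

Let $g$ be the product metric on $S^2\times S^2$, and let $J_j$ and $\omega_j$ be the complex structure and the area form of the $j$-th factor. The K\"ahler structure and its reflection are
\begin{align*}
J=(J_1,J_2),\quad \omega=\omega_1+\omega_2,\qquad \tilde J=(J_1,-J_2),\quad\tilde\omega=\omega_1-\omega_2.
\end{align*}
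The word Lagrangian refers to $\omega$ unless stated otherwise.

Let $F=(F_1,F_2):\Sigma^2\to S^2\times S^2$ be a Lagrangian immersion of an oriented surface, with second fundamental form $\sigma$. The cubic form
\begin{align*}
h(X,Y,Z)=g\big(\sigma(X,Y),J\d F(Z)\big)
\end{align*}
is totally symmetric, and it is trace-free if and only if $F$ is minimal. Following \cite{CU}, we denote the Jacobian of $F_1$ by $C$. Thus
\begin{align*}
F^*\omega_1=-F^*\omega_2=C\,\d A,\qquad F^*\tilde\omega=2C\,\d A.
\end{align*}
By Wirtinger's inequality $|C|\leq\frac12$, with equality exactly where the tangent plane is invariant under $\tilde J$. Such points will be called \emph{complex points}. The zeros of $C$, where the tangent plane is Lagrangian for both $\omega$ and $\tilde\omega$, will be called \emph{split points}.

We need two known results. The first comes from the fact that $F_1$ is harmonic and that its holomorphic Hopf differential vanishes exactly at the complex points.

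\begin{prop}[Propositions 2 and 5 in \cite{CU}]\label{CP}
Let $F:\Sigma^2\to S^2\times S^2$ be a closed oriented minimal Lagrangian surface. Then either $|C|\equiv\frac12$ and $F(\Sigma)$ is an antidiagonal sphere, or $F$ has only finitely many complex points. The first case holds if $\Sigma$ is a sphere.
\end{prop}

The second is an equation for $C$, which we state in our scaling.

\begin{lem}[see the proof of Theorem 2 in \cite{CU}]\label{LC}
On an oriented minimal Lagrangian surface with Gauss curvature $K$,
\begin{align*}
\Delta C+4(1+4C^2-K)\,C=0.
\end{align*}
\end{lem}

\section{Local Equations}

Let $F:\Sigma^2\to S^2\times S^2$ be an oriented minimal Lagrangian surface. A \emph{lift} at $p\in\Sigma$ is a pair $\psi=(\psi_1,\psi_2)\in S^3\times S^3$ with $\pi(\psi_j)=F_j(p)$. It determines a real linear map $\eta=(\eta_1,\eta_2):T_p\Sigma\to\C^2$ by
\begin{align*}
\d F_j(X)=\d\pi_{\psi_j}\big(\eta_j(X)\psi_j^*\big).
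\end{align*}
In these coordinates $J$ is multiplication by $i$, and $\tilde J(z_1,z_2)=(iz_1,-iz_2)$. The map $\eta$ is an isometry onto a Lagrangian plane. Hence, for a positively oriented orthonormal basis $e_1,e_2$, the matrix $U=(\eta_j(e_k))$ is unitary, and its determinant does not depend on the basis. We say that $\psi$ is \emph{adapted} if $\det U=1$. In that case
\begin{align}\label{U}
U=\begin{pmatrix}A&B\\-\bar B&\bar A\end{pmatrix},\qquad |A|^2+|B|^2=1,\qquad C=\Im(\bar AB).
\end{align}

Replacing $\psi_j$ by $e^{it_j}\psi_j$ multiplies $\eta_j$ by $e^{2it_j}$. Therefore adapted lifts exist, and each of them extends to a smooth adapted lift near $p$. If $\psi$ is adapted, then the adapted lifts at $p$ are exactly
\begin{align}\label{gauge}
(e^{it}\psi_1,\ \pm e^{-it}\psi_2),\qquad t\in\R.
\end{align}
Moreover, $(\psi_1,\psi_2)$ is adapted if and only if $(\psi_1,i\psi_2)$ is adapted for the opposite orientation of $\Sigma$.

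For a smooth local lift there are real $1$-forms $\rho_1,\rho_2$ such that
\begin{align}\label{frame}
\d\psi_j=i\rho_j\psi_j+\eta_j\psi_j^*,\qquad \d\psi_j^*=-\bar\eta_j\psi_j-i\rho_j\psi_j^*.
\end{align}

\begin{prop}\label{PLE}
Adapted lifts have the following properties.
\begin{enumerate}
\item $|\eta_j(e_1)|^2+|\eta_j(e_2)|^2=1$ for $j=1,2$.
\item For every nonzero $\zeta\in\eta(T_p\Sigma)$, the plane $\eta(T_p\Sigma)$ is the real span of $\zeta$ and $\zeta^*$.
\item $\rho_1+\rho_2=0$ for every smooth adapted lift.
\item Every adapted lift at $p$ has a smooth adapted extension which satisfies
\begin{align}\label{center}
\d\psi_j=\eta_j\psi_j^*,\qquad \Delta\psi_j=-\psi_j\qquad\text{at }p.
\end{align}
\end{enumerate}
\end{prop}

\begin{proof}
Statement (1) is read off from the rows of \eqref{U}. The columns give $\eta(e_2)=\eta(e_1)^*$, so $\eta(T_p\Sigma)$ is invariant under the real linear map $\zeta\mapsto\zeta^*$. Since $\zeta^*$ is orthogonal to $\zeta$, we obtain (2).

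For a local section $\psi$ of $\pi$, differentiating $\d\psi=i\rho\psi+\eta\psi^*$ gives $\d\eta=2i\rho\wedge\eta$. This is the first structure equation of $S^2$, so the unit vector field $\varepsilon=\d\pi(\psi^*)$ satisfies $\nabla\varepsilon=-2i\rho\,\varepsilon$. The last formula is preserved when $\psi$ is multiplied by a function $e^{it}$, and thus it holds for lifts of the maps $F_j$ as well. Taking the components of $\sigma=\nabla\d F$, we find
\begin{align}\label{sff}
(\nabla_X\eta_j)(Y)-2i\rho_j(X)\eta_j(Y)=i\sum_{l}h(X,Y,e_l)\,\eta_j(e_l).
\end{align}
In an orthonormal frame which is parallel at the point considered, \eqref{sff} reads
\begin{align*}
X(U)=2i\begin{pmatrix}\rho_1(X)&0\\0&\rho_2(X)\end{pmatrix}U+iUh_X,\qquad h_X=\big(h(X,e_k,e_l)\big).
\end{align*}
As $\det U=1$ and $\operatorname{tr}h_X=0$, we get $0=\operatorname{tr}(U^{-1}X(U))=2i(\rho_1+\rho_2)(X)$, which is (3).

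To prove (4), take any adapted extension and replace it by $(e^{it}\psi_1,e^{-it}\psi_2)$, where $t$ is a function with $t=0$, $\d t=-\rho_1$ and $\Delta t=-\dv\rho_1$ at $p$. The new $\rho_1$ and its divergence vanish at $p$, and by (3) the same is true of $\rho_2$. The trace of \eqref{sff} then gives $\dv\eta_j=0$ at $p$. By \eqref{frame} and (1),
\begin{align*}
\Delta\psi_j=\sum_k\eta_j(e_k)\,\d\psi_j^*(e_k)=-\sum_k|\eta_j(e_k)|^2\psi_j=-\psi_j
\end{align*}
at $p$.
\end{proof}

Statement (1) corresponds to Proposition 3.1(1) in \cite{Lee} and also appears in \cite{CU}. It is the reason why the two factors can be weighted independently in Section 4. The next lemma is the pointwise form of the splitting used in \cite{Lee} (compare also Proposition 1 in \cite{CU}).

\begin{lem}\label{SP}
At a split point there is an orthonormal basis $e_1,e_2$ such that $\d F_1(e_2)=0$ and $\d F_2(e_1)=0$.
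\end{lem}

\begin{proof}
Since $C=0$, we can choose a positively oriented orthonormal basis with $e_2\in\ker\d F_1$. Then $B=0$ in \eqref{U}, and so $\eta_2(e_1)=0$.
\end{proof}

For $p,q\in\Sigma$, choose adapted lifts $\psi$ at $p$ and $\chi$ at $q$, and define
\begin{align*}
\tau(p,q)=\big|\Im\big(\ip{\chi_1}{\psi_1}\ip{\chi_2}{\psi_2}\big)\big|,\qquad d_j(p,q)=\dist(F_j(p),F_j(q)).
\end{align*}
By \eqref{gauge}, $\tau$ does not depend on the lifts. It is continuous on $\Sigma\times\Sigma$, and $\tau(p,p)=0$. Near the diagonal it measures the cubic form, as does the corresponding function on $\CP^2$ in \cite{LMY}.

\begin{lem}\label{EXP}
Let $\gamma$ be a geodesic of $\Sigma$ with $\dot\gamma(0)=v$. Then, as $t\to0^+$,
\begin{align*}
\tau(\gamma(-t),\gamma(t))=\frac43|h(v,v,v)|\,t^3+O(t^4).
\end{align*}
\end{lem}

\begin{proof}
Using \eqref{gauge}, choose an adapted lift $\psi(t)$ along $\gamma$ with $\rho_1(\dot\gamma)=0$. By Proposition \ref{PLE}(3), $\rho_2(\dot\gamma)=0$ too. Put $\xi_j=\eta_j(\dot\gamma)$. Then
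\begin{align*}
\dot\psi_j=\xi_j\psi_j^*,\qquad\ddot\psi_j=\dot\xi_j\psi_j^*-|\xi_j|^2\psi_j.
\end{align*}
Differentiating $\Im\ip{\ddot\psi_j}{\psi_j}=0$ gives $\Im\ip{\dddot\psi_j}{\psi_j}=-\Im\ip{\ddot\psi_j}{\dot\psi_j}$. By Taylor's formula, with coefficients evaluated at $t=0$,
\begin{align*}
\Im\ip{\psi_j(t)}{\psi_j(-t)}&=\Big(\frac13\Im\ip{\dddot\psi_j}{\psi_j}-\Im\ip{\ddot\psi_j}{\dot\psi_j}\Big)t^3+O(t^4)\\
&=-\frac43\Im(\dot\xi_j\bar\xi_j)\,t^3+O(t^4),
\end{align*}
while $\Re\ip{\psi_j(t)}{\psi_j(-t)}=1+O(t^2)$. Finally, \eqref{sff} and the unitarity of $U$ give $\dot\xi_1\bar\xi_1+\dot\xi_2\bar\xi_2=ih(v,v,v)$ at $t=0$. The lemma follows by multiplying the expansions for $j=1,2$.
\end{proof}

\section{Global Inequalities}

Let $F:\Sigma\to S^2\times S^2$ and $F':\Sigma'\to S^2\times S^2$ be closed oriented minimal Lagrangian surfaces, and fix weights $\alpha_1,\alpha_2>0$. Consider the function
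\begin{align}\label{f}
f(p,\psi,q,\chi)=\alpha_1\Re\ip{\chi_1}{\psi_1}+\alpha_2\Re\ip{\chi_2}{\psi_2},
\end{align}
where $\psi$ is an adapted lift of $F$ at $p$ and $\chi$ is an adapted lift of $F'$ at $q$. Its domain is compact, so it has a maximum. We write $d_j=\dist(F_j(p),F_j'(q))$.

\begin{lem}\label{MP}
Suppose that $f$ attains its maximum at $(p,\psi,q,\chi)$ and that $F(p)\neq F'(q)$. Then $p$ and $q$ are complex points, and
\begin{align}\label{ratio}
\alpha_1\sin d_1=\alpha_2\sin d_2\neq0.
\end{align}
\end{lem}

\begin{proof}
Extend $\psi$ and $\chi$ as in Proposition \ref{PLE}(4), and let $\eta,\eta'$ be the associated forms. By \eqref{gauge}, the function
\begin{align*}
u(x,y,t)=\alpha_1\Re\big(e^{it}\ip{\chi_1(y)}{\psi_1(x)}\big)+\alpha_2\Re\big(e^{-it}\ip{\chi_2(y)}{\psi_2(x)}\big),
\end{align*}
defined on an open subset of $\Sigma\times\Sigma'\times\R$, has a maximum at $(p,q,0)$. All computations below take place at this point. By \eqref{star} we may write
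\begin{align*}
\chi_j=a_j\psi_j+b_j\psi_j^*,\qquad\chi_j^*=-\bar b_j\psi_j+\bar a_j\psi_j^*.
\end{align*}
By \eqref{dist}, $|b_j|=\sin d_j$. Hence the vector
\begin{align*}
\zeta=(\alpha_1b_1,\alpha_2b_2)\in\C^2
\end{align*}
is not zero.

Let $\Pi=\eta(T_p\Sigma)$ and $\Pi'=\eta'(T_q\Sigma')$. For $X\in T_p\Sigma$ and $Y\in T_q\Sigma'$, put $P=\eta(X)$ and $Q=\eta'(Y)$. From \eqref{center} we obtain
\begin{align}\label{der}
X\ip{\chi_j}{\psi_j}=b_j\bar P_j,\qquad Y\ip{\chi_j}{\psi_j}=-\bar b_jQ_j,\qquad XY\ip{\chi_j}{\psi_j}=\bar a_jQ_j\bar P_j.
\end{align}
Thus
\begin{align*}
0=\d u(X,Y,0)=\Re\ip{\zeta}{P-Q}
\end{align*}
for all $P\in\Pi$ and $Q\in\Pi'$, that is, $\zeta$ is normal to both planes. They are Lagrangian, so both contain $i\zeta$. Proposition \ref{PLE}(2) now shows that
\begin{align*}
\Pi=\Pi'.
\end{align*}

We can therefore choose orthonormal bases $e_1,e_2$ of $T_p\Sigma$ and $e_1',e_2'$ of $T_q\Sigma'$ with $\eta(e_k)=\eta'(e_k')$. Set $V_k=(e_k,e_k',0)$. By \eqref{center}, \eqref{der} and Proposition \ref{PLE}(1),
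\begin{align*}
\sum_k\Hess u(V_k,V_k)&=\Delta_xu+\Delta_yu+2\sum_j\alpha_j\Re(\bar a_j)\sum_k|\eta_j(e_k)|^2\\
&=-u-u+2u=0.
\end{align*}
Since $\Hess u$ is negative semidefinite, $V_1$ and $V_2$ belong to its kernel. In particular $\Hess u(V_k,\partial_t)=0$. At $t=0$ we have
\begin{align*}
\partial_tu=-\alpha_1\Im\ip{\chi_1}{\psi_1}+\alpha_2\Im\ip{\chi_2}{\psi_2},
\end{align*}
and \eqref{der} gives $V_k\ip{\chi_j}{\psi_j}=2i\Im(b_j\bar P_j)$ with $P=\eta(e_k)$. Consequently,
\begin{align}\label{refl}
0=-\Im(\zeta_1\bar P_1)+\Im(\zeta_2\bar P_2)=\Re\ip{\tilde J\zeta}{P}\qquad\text{for all }P\in\Pi.
\end{align}
So the normal plane of $\Pi=\Pi'$ is spanned by $\zeta$ and $\tilde J\zeta$. It follows that $\Pi=\Pi'$ is invariant under $\tilde J$, which means that $p$ and $q$ are complex points. Taking $P=i\zeta$ in \eqref{refl} gives $|\zeta_1|=|\zeta_2|$, and this is \eqref{ratio}.
\end{proof}

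The degenerate case can be avoided by the choice of weights.

\begin{lem}\label{GW}
Suppose that $F$ and $F'$ have finitely many complex points. Then, for all but finitely many values of $\alpha_1/\alpha_2$, every maximum point of $f$ satisfies $F(p)=F'(q)$.
\end{lem}

\begin{proof}
There are finitely many pairs $(p,q)$ of complex points, and each of them satisfies \eqref{ratio} for at most one value of $\alpha_1/\alpha_2$. For all other values the claim follows from Lemma \ref{MP}.
\end{proof}

We now compare a surface with itself, taken with the opposite orientation. Define
\begin{align*}
\delta(F)=\max\{\tau(p,q): F(p)=F(q)\}.
\end{align*}
Since $\tau$ vanishes on the diagonal, $\delta(F)=0$ whenever $F$ is an embedding.

\begin{prop}[Two-point inequality]\label{GI}
Let $F:\Sigma^2\to S^2\times S^2$ be a closed oriented minimal Lagrangian surface with finitely many complex points. Then
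\begin{align}\label{main}
\tau\leq\sin d_1\,\sin d_2+\delta(F)
\end{align}
on all of $\Sigma\times\Sigma$.
\end{prop}

\begin{proof}
Let $\Sigma'$ be $\Sigma$ with the opposite orientation, and let $F'=F$. The adapted lifts of $F'$ at $q$ are the pairs $(\chi_1,i\chi_2)$, where $\chi$ is adapted for $F$. With $a_j=\ip{\chi_j}{\psi_j}$, the function \eqref{f} becomes
\begin{align*}
f=\Re(\alpha_1a_1+i\alpha_2a_2)=\Re(\alpha_1a_1-i\alpha_2\bar a_2).
\end{align*}
Fix $p$ and $q$. As the lifts vary, $(a_1,a_2)$ runs through the pairs $(e^{it}a_1,\pm e^{-it}a_2)$. Hence the largest value of $f$ over $(p,q)$ is $\max_\pm|\alpha_1a_1\pm i\alpha_2\bar a_2|$, and its square is
\begin{align*}
G(p,q)=\alpha_1^2\cos^2d_1+\alpha_2^2\cos^2d_2+2\alpha_1\alpha_2\,\tau(p,q).
\end{align*}
By Lemma \ref{GW}, for all but finitely many $r=\alpha_1/\alpha_2$ the maximum of $G$ is attained at a pair with $F(p)=F(q)$. For these values of $r$ we get $G\leq\alpha_1^2+\alpha_2^2+2\alpha_1\alpha_2\delta(F)$ everywhere, or equivalently
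\begin{align*}
2\big(\tau-\delta(F)\big)\leq r\sin^2d_1+\frac1r\sin^2d_2.
\end{align*}
By continuity this holds for every $r>0$. At each pair $(p,q)$, the infimum of the right-hand side over $r$ is $2\sin d_1\sin d_2$.
\end{proof}

When $\delta(F)=0$, the right-hand side of \eqref{main} is in general of second order near the diagonal, while the left-hand side is of third order. At a split point, however, the right-hand side drops to fourth order in two directions.

\begin{lem}\label{SO}
In the situation of Proposition \ref{GI}, assume that $\delta(F)=0$. Then $\sigma=0$ and $\nabla C=0$ at every split point.
\end{lem}

\begin{proof}
Let $e_1,e_2$ be the basis given by Lemma \ref{SP} at a split point $p$, and let $\gamma$ be the geodesic with $\dot\gamma(0)=e_1$. The curve $F_2\circ\gamma$ has zero velocity at $t=0$. In a chart of $S^2$, the quadratic terms of its expansions at $t$ and at $-t$ agree. Therefore
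\begin{align*}
d_1(\gamma(-t),\gamma(t))=O(t),\qquad d_2(\gamma(-t),\gamma(t))=O(t^3).
\end{align*}
By \eqref{main}, $\tau(\gamma(-t),\gamma(t))=O(t^4)$, and Lemma \ref{EXP} gives $h(e_1,e_1,e_1)=0$. Exchanging the roles of the factors, we get $h(e_2,e_2,e_2)=0$. Since $h$ is symmetric and trace-free, its remaining components are
\begin{align*}
h(e_1,e_2,e_2)=-h(e_1,e_1,e_1)=0,\qquad h(e_1,e_1,e_2)=-h(e_2,e_2,e_2)=0.
\end{align*}
Thus $\sigma=0$ at $p$. As $\omega_1$ is parallel, for a positively oriented orthonormal basis we have
\begin{align*}
X(C)=\omega_1\big(\sigma(X,e_1),\d F(e_2)\big)+\omega_1\big(\d F(e_1),\sigma(X,e_2)\big),
\end{align*}
and hence $\nabla C=0$ at $p$.
\end{proof}

\begin{rmk}
Suppose that $F$ is the orientation cover of a non-orientable surface. At the two preimages of a point, adapted lifts are related by $\chi=(\psi_1,i\psi_2)$. Then $\delta(F)=1$ and \eqref{main} carries no information. This is why the argument does not exclude the Klein bottle of \cite{CU}.
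\end{rmk}

\section{Proof of the Main Results}

Since $\delta(F)=0$ for an embedding, Theorem \ref{MTHM} is a special case of the following statement about immersions.

\begin{thm}\label{IMM}
Let $F:\Sigma^2\to S^2\times S^2$ be a closed oriented minimal Lagrangian surface with $\delta(F)=0$. Then either $|C|\equiv\frac12$ and $F(\Sigma)$ is an antidiagonal sphere, or $C\equiv0$ and $F(\Sigma)$ is a product of two great circles.
\end{thm}

\begin{proof}
Assume that the first case does not hold. By Proposition \ref{CP}, $F$ has finitely many complex points and $\Sigma$ is not a sphere. Then $C$ has a zero, for otherwise $F_1:\Sigma\to S^2$ would be a covering map.

Suppose that $C\not\equiv0$. Since $\Sigma$ is connected, there are points of $\{C\neq0\}$ arbitrarily close to $\{C=0\}$. Take one whose distance $r$ from $\{C=0\}$ is less than the injectivity radius. The open geodesic disc of radius $r$ about it contains no zero of $C$, and it has a zero $p$ on its boundary. By Lemma \ref{LC}, $C$ solves a linear elliptic equation with bounded coefficients. Hopf's boundary point lemma \cite[Lemma 3.4]{GT} applies without a sign condition on the zeroth order coefficient, because $C(p)=0$. It gives $\nabla C(p)\neq0$, which contradicts Lemma \ref{SO}.

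Therefore $C\equiv0$, that is, $F$ is Lagrangian for both $\omega$ and $\tilde\omega$. Every point is a split point, so $F$ is totally geodesic by Lemma \ref{SO}. As $\Sigma$ is complete, $F(\Sigma)$ is the image of one tangent plane under the exponential map of $S^2\times S^2$. By Lemma \ref{SP} this plane is a product of two lines, and its image is a product of two great circles.
\end{proof}

\begin{proof}[Proof of Theorem \ref{FR}]
After passing to orientation covers, we may assume that both surfaces $F$ and $F'$ are oriented. If both have finitely many complex points, they intersect by Lemma \ref{GW}. By Proposition \ref{CP}, it remains to treat the case where one of them, say $F'(\Sigma')$, is an antidiagonal sphere. After a rotation of the second factor, $F'(\Sigma')$ is the graph of the antipodal map.

Suppose that $F(\Sigma)$ is disjoint from this graph. For an adapted lift $\psi$ of $F$, put
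\begin{align*}
m=\ip{\psi_1}{\psi_2},\qquad W=\ip{\psi_1}{\psi_2^*},\qquad w=\Re(\bar\lambda W),\quad\text{where }\lambda=e^{i\pi/4}.
\end{align*}
By \eqref{dist}, $|m|^2$ is a smooth positive function on $\Sigma$. By \eqref{gauge}, $w$ is well defined up to sign, so it is a smooth function on $\Sigma$ or on a double cover of $\Sigma$. At any given point, \eqref{star}, \eqref{U} and \eqref{center} give
\begin{align*}
\d W&=\bar m\eta_1-m\eta_2,\\
\Delta W&=-2W+2\sum_k\eta_1(e_k)\eta_2(e_k)\,\overline W=-2W+4iC\,\overline W.
\end{align*}
It follows that $\Delta w=-2(1-2C)w$. Moreover, $\d w(e_1)=\Re(m\beta)$ and $\d w(e_2)=\Re(im\beta)$, where $\beta=\lambda\bar A+\bar\lambda\bar B$ satisfies $|\beta|^2=1-2C$. Hence
\begin{align*}
|\nabla w|^2=|m|^2(1-2C),\qquad \Delta w+\frac{2w}{|m|^2}|\nabla w|^2=0.
\end{align*}
By the strong maximum principle $w$ is constant, and so $C\equiv\frac12$. By Proposition \ref{CP}, $F(\Sigma)$ is the graph of an orientation-reversing isometry. Its composition with the antipodal map is a rotation of $S^2$ and has a fixed point. Thus the two graphs meet, which is a contradiction.
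\end{proof}

\begin{proof}[Proof of Corollary \ref{EX}]
Let $L$ be an embedded monotone torus, and let $\alpha_H=\omega(\vec H,\cdot)|_L$ be its mean curvature form, where $\vec H=\operatorname{tr}\sigma$. The Ricci form of $S^2\times S^2$ is $4\omega$. By the formula of Cieliebak and Goldstein \cite{CG}, every disc $D$ with boundary on $L$ satisfies
\begin{align*}
\int_{\partial D}\alpha_H=\pm\Big(\pi\mu(D)-4\int_D\omega\Big),
\end{align*}
where $\mu$ is the Maslov index and the sign is a matter of convention. The sphere $S^2\times\{\mathrm{pt}\}$ has Maslov index $4$ and area $\pi$. This fixes the monotonicity constant and shows that the right-hand side vanishes. Every loop in $L$ bounds a disc in $S^2\times S^2$, so $\alpha_H$ is exact.

By \cite{Oh93}, $L$ is critical under Hamiltonian deformations if and only if $\alpha_H$ is coclosed. In that case $\alpha_H=0$, so $L$ is minimal, and it is a product of great circles by Theorem \ref{MTHM}. The last assertion follows because Hamiltonian isotopies preserve embeddedness and monotonicity. That there are infinitely many exotic classes is the theorem of Vianna \cite{Vianna}.
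\end{proof}

\begin{proof}[Proof of Corollary \ref{CH}]
Identify $\C^2\otimes\C^2$ unitarily with $\C^4$ in such a way that the symmetric bilinear form $\det\otimes\det$ becomes the standard one, $z\cdot z'=\sum z_kz_k'$. The map $([\psi_1],[\psi_2])\mapsto[\psi_1\otimes\psi_2]$ is then a holomorphic isometry of $S^2\times S^2$ onto the quadric $\{z\cdot z=0\}\subset\CP^3$. Put $Z=(X+iN)/\sqrt2$. The Gauss map $F=[Z]$ is a minimal Lagrangian immersion (see Section 4.3 in \cite{CU}).

We have $\ip{\d Z}{Z}=0$. By Proposition \ref{PLE}(3), the same equation holds for $\psi_1\otimes\psi_2$ when $\psi$ is a smooth adapted lift of $F$. Together with \eqref{gauge} and the connectedness of $\Sigma$, this shows that $\psi_1\otimes\psi_2=\pm cZ$ for a single constant $c$ with $|c|=1$. Therefore
\begin{align*}
\tau(p,q)=|\Im\ip{Z(q)}{Z(p)}|.
\end{align*}
If $\delta(F)>0$, there are $p,q$ with $Z(q)=e^{-i\theta}Z(p)$ and $\sin\theta\neq0$. Exchanging $p$ and $q$ if necessary, we may take $0<\theta<\pi$, and this is the assertion.

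Suppose instead that $\delta(F)=0$. Let $\pm\kappa$ be the principal curvatures of $X$, and let $e_1,e_2$ be orthonormal for the metric induced by $F$. We compute $|\sum_k\d Z(e_k)\cdot\d Z(e_k)|$ once in principal directions and once from \eqref{U} and \eqref{frame}. The result is
\begin{align*}
\frac{2|1-\kappa^2|}{1+\kappa^2}=2\Big|\sum_k\eta_1(e_k)\eta_2(e_k)\Big|=4|C|.
\end{align*}
By Theorem \ref{IMM}, either $\kappa\equiv0$ or $\kappa^2\equiv1$. In the first case $X(\Sigma)$ is a great sphere. In the second it is a flat minimal surface, and hence a Clifford torus \cite{Lawson}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Brendle}
S.~Brendle.
Embedded minimal tori in $S^3$ and the Lawson conjecture.
\emph{Acta Math.}, 211:177--190, 2013.

\bibitem{CU}
I.~Castro and F.~Urbano.
Minimal Lagrangian surfaces in $\mathbb S^2\times\mathbb S^2$.
\emph{Comm. Anal. Geom.}, 15:217--248, 2007. Numbering as in arXiv:math/0601637.

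\bibitem{CG}
K.~Cieliebak and E.~Goldstein.
A note on the mean curvature, Maslov class and symplectic area of Lagrangian immersions.
\emph{J. Symplectic Geom.}, 2:261--266, 2004.

\bibitem{EP}
M.~Entov and L.~Polterovich.
Rigid subsets of symplectic manifolds.
\emph{Compos. Math.}, 145:773--826, 2009.

\bibitem{Frankel}
T.~Frankel.
On the fundamental group of a compact minimal submanifold.
\emph{Ann. of Math.}, 83:68--73, 1966.

\bibitem{GT}
D.~Gilbarg and N.~S. Trudinger.
\emph{Elliptic Partial Differential Equations of Second Order}.
Springer, 2001.

\bibitem{Hitchin}
N.~J. Hitchin.
Harmonic maps from a $2$-torus to the $3$-sphere.
\emph{J. Differential Geom.}, 31:627--710, 1990.

\bibitem{KZ}
S.~Kobayashi and S.~Zeng.
Minimal Lagrangian surfaces in the two dimensional complex quadric via the loop group method.
arXiv:2510.15326, 2025.

\bibitem{Lawson}
H.~B. Lawson.
Local rigidity theorems for minimal hypersurfaces.
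\emph{Ann. of Math.}, 89:187--197, 1969.

\bibitem{Lee}
J.~Lee.
Closed Lagrangian self-shrinkers in $\R^4$ symmetric with respect to a hyperplane.
arXiv preprint, 2020.

\bibitem{LMY}
Y.~Luo, H.~Ma, and J.~Yin.
Uniqueness of embedded minimal Lagrangian tori in $\CP^2$.
arXiv:2609.18749, 2026.

\bibitem{Oh93}
Y.-G. Oh.
Volume minimization of Lagrangian submanifolds under Hamiltonian deformations.
\emph{Math. Z.}, 212:175--192, 1993.

\bibitem{Oh94}
Y.-G. Oh.
Mean curvature vector and symplectic topology of Lagrangian submanifolds in Einstein--K\"ahler manifolds.
\emph{Math. Z.}, 216:471--482, 1994.

\bibitem{Vianna}
R.~Vianna.
Infinitely many monotone Lagrangian tori in del Pezzo surfaces.
\emph{Selecta Math. (N.S.)}, 23:1955--1996, 2017.

\bibitem{Zeng}
S.~Zeng.
$\R$-equivariant minimal Lagrangian surfaces in the complex quadric $Q_2$ and the complex hyperbolic quadric $Q_2^*$.
arXiv:2610.09555, 2026.

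\end{thebibliography}

\end{document}
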